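\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,lmodern}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Global dispersion of whistler waves]{Dispersion of whistler waves and global stability for 3D electron MHD}
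\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a uniform magnetic field is globally nonlinearly stable for the three-dimensional electron magnetohydrodynamic equations without resistivity. Small, smooth and localized perturbations, with no symmetry assumed, exist for all time, decay at the optimal rate $t^{-1}$ and scatter to linear whistler waves, whose dispersion relation is $\xi_3|\xi|$. The equation is quadratic and quasilinear, it loses a derivative, and the decay is not integrable in time. The proof combines an $L^4$ dispersive estimate, a global-in-time local smoothing estimate and a null identity for the Hall term.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A uniform magnetic field in an ideal conducting fluid carries Alfv\'en waves, which do not disperse. Rotation about the field and the Hall effect both turn them into dispersive waves, with a dispersion relation of the form $\xi_3h(|\xi|)$. Knobel and Yao \cite{KY26} proved $t^{-1}$ decay for a class of such waves and deduced a lifespan of order $\eps^{-2}/|\log\eps|$ for the rotating MHD equations. Since $t^{-1}$ is not integrable, the linear theory cannot decide whether this dispersion controls the nonlinear dynamics for all time. We show that it does so for the electron MHD equations
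\begin{equation}\label{eq:emhd}
\p_tB+\curl(\curl B\times B)=0,\qquad \dive B=0,\qquad B:\R_+\times\R^3\to\R^3 .
\end{equation}
This system describes a magnetic field frozen into an electron fluid that moves through immobile ions. It is a basic model for plasmas at small scales and for the crust of neutron stars \cite{GR92}. It contains no dissipation.

Writing $B=e_3+b$ and $j=\curl b$, we obtain
\begin{equation}\label{eq:nl}
\p_tb+\p_3\curl b+\curl(j\times b)=0,\qquad \dive b=0,\qquad b(0)=b_0 .
\end{equation}
Let $\PP$ be the Leray projection and $\Pi_\pm=\frac12(\PP\pm|D|^{-1}\curl)$. Since $\curl\Pi_\pm=\pm|D|\Pi_\pm$, the linearized equation is solved by the \emph{whistler waves}
\begin{equation*}
U(t)b_0=\sum_\pm e^{\mp it\sigma(D)}\Pi_\pm b_0,\qquad \sigma(\xi)=\xi_3|\xi| .
\end{equation*}
This is the case $h(r)=r$ of \cite{KY26}. It is also the rapid rotation limit of the slow magneto-Coriolis branch: for field strength $\alpha$ and angular velocity $\Omega\gg\alpha|\xi|$, that branch is $\pm\frac{\alpha^2}{2\Omega}\sigma(\xi)$ to leading order.

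For an integer $M$, let $X$ be the space with norm
\[
\|b\|_X=\|b\|_{H^{M+1/2}}+\|\jb{x}^Mb\|_{L^2}.
\]

\begin{thm}\label{thm:main}
There is an integer $M$ such that for every $\delta>0$ there is $\eps_0>0$ with the following property. If $\dive b_0=0$ and $\|b_0\|_X\le\eps\le\eps_0$, then \eqref{eq:nl} has a unique global solution
\[
b\in C([0,\infty);H^M)\cap L^\infty_{\rm loc}([0,\infty);X).
\]
\begin{enumerate}
\item[(i)] \emph{Stability and decay.} For all $t\ge0$,
\[
\|b(t)\|_{H^M}\lesssim\eps,\qquad \|b(t)\|_{W^{3,\infty}}\lesssim\frac{\eps}{1+t},\qquad \|b(t)\|_{L^4}\lesssim\frac{\eps}{(1+t)^{3/4-\delta}} .
\]
\item[(ii)] \emph{Scattering.} There is $b_\infty\in H^M$ with $\|b(t)-U(t)b_\infty\|_{H^M}\to0$ and
\[
\|b(t)-U(t)b_\infty\|_{L^2}\lesssim\eps^2(1+t)^{-1/2}.
\]
\item[(iii)] \emph{Optimality.} Fix a divergence-free $b_*$ with $\|b_*\|_X=1$ and $\int_\R b_*\,dx_3\not\equiv0$. If $b_0=\eps b_*$ and $\eps>0$ is small enough, then $\liminf_{t\to\infty}t\|b(t)\|_{L^\infty}>0$.
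\end{enumerate}
\end{thm}

If $B$ solves \eqref{eq:emhd}, so does $\alpha B(\alpha t,x)$. Hence a strong field regularizes perturbations of any size.

\begin{cor}
For every divergence-free $b_0\in X$ and every $\alpha>\eps_0^{-1}\|b_0\|_X$, equation \eqref{eq:emhd} has a global classical solution with $B(0)=\alpha e_3+b_0$.
\end{cor}

\begin{remark}
The integer $M$ is large and we do not compute it. The proof uses the scaling symmetry of \eqref{eq:nl}, so it does not apply as it stands to the full Hall-MHD system or to rotating MHD.
\end{remark}

\subsection{Literature overview}
With resistivity, local and small data global well-posedness for Hall-MHD go back to \cite{CDL14}. Without resistivity the Hall term loses a derivative, and even local existence can fail. Chae and Weng \cite{CW16} showed that Hall-MHD is not globally well-posed in Sobolev spaces. Jeong and Oh \cite{JO22,JO24a} proved strong ill-posedness for Hall and electron MHD, including for data arbitrarily close to $B=0$.

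The closest earlier result is \cite{JO24b}, where Jeong and Oh prove \emph{local} well-posedness of \eqref{eq:emhd} for nonvanishing, nontrapping and possibly large perturbations of $e_3$, at much lower regularity than ours. Dai \cite{Dai23} obtained global solutions near a uniform field in a $2\frac12$-dimensional setting with partial resistivity. To our knowledge, Theorem~\ref{thm:main} is the first global existence result for \eqref{eq:emhd} for an open set of three-dimensional data.

For ideal MHD, global stability of a uniform field is due to Bardos, Sulem and Sulem \cite{BSS88}. It rests on the separation of counter-propagating Alfv\'en waves, which is not enough here, since co-propagating whistlers interact. Our problem is closer to the rotating Euler equations, where $h(r)=r^{-1}$. There, global solutions were constructed by Guo, Pausader and Widmayer \cite{GPW23} under axisymmetry, and by Ren and Tian \cite{RT24} in general. From these works we take the idea of combining many scaling and rotation derivatives with fractional regularity in the remaining direction. Ren and Tian also use a cancellation between waves of equal wave number. For whistlers, this cancellation is known in the physics literature \cite{Lyu13}.

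We also use the vector field method \cite{Kla85} and the notion of space-time resonance \cite{GMS09}. Our energy estimate is a form of Kato smoothing \cite{Kat83}. As in \cite{JO24b}, it relies on the vertical group velocity being comparable to $|\xi|$.

\subsection{Dispersive estimates with vector fields}
We write
\[
r=|\xi|,\qquad \omega=\xi/r,\qquad \theta=\xi_3/r,\qquad S_0=x\cdot\nabla,\qquad \Theta_0=x_1\p_2-x_2\p_1,
\]
and for $R\ge1$ we set
\[
\|g\|_{Y_R}=\sum_{i+l\le4}\|\jb{x/R}S_0^i\Theta_0^lg\|_{L^2}.
\]

\begin{thm}\label{thm:disp}
Let $\hat g$ be supported in $\{\frac12\le r\le2\}$ and let $u(t)=e^{\pm it\sigma(D)}g$. For $R\ge1$ and $0<\delta<\frac1{10}$,
\begin{align}
\|u(t)\|_{L^\infty}&\lesssim\jb t^{-1/2+\delta}\|g\|_{L^2}^{1/2}\big(\|g\|_{L^2}+\|S_0g\|_{L^2}\big)^{1/2},\label{d:a}\\
\|u(t)\|_{L^\infty}&\lesssim\jb t^{-1}R^{1/2+\delta}\|g\|_{Y_R},\label{d:b}\\
\|u(t)\|_{L^4}&\lesssim\jb t^{-3/4+\delta}R^{1/2}\|g\|_{Y_R},\label{d:c}\\
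\|\p_3u(t)\|_{L^\infty}&\lesssim\jb t^{-4/3+\delta}R^{5/6}\|g\|_{Y_R},\label{d:d}\\
\|\p_3u\|_{L^3(\R;L^4)}&\lesssim\|g\|_{L^2}.\label{d:e}
\end{align}
\end{thm}

\begin{remark}
The $t^{-1}$ decay from $L^1$ to $L^\infty$ is known and sharp \cite{HLR19,KY26}. Interpolation with $L^2$ gives only $t^{-1/2}$ in $L^4$. What matters for us is the better rate in \eqref{d:c}, and that \eqref{d:b} and \eqref{d:c} cost only about half a power of $R$.
\end{remark}

\subsection{Proof strategy and overview}
Let $f(t)=U(-t)b(t)$ be the profile. Its increment between times $T$ and $2T$ is essentially supported in $|x|\lesssim T$. By Theorem~\ref{thm:disp}, sharp decay therefore follows if these increments are $O(T^{-1/2-\gamma})$ in $L^2$ for some $\gamma>0$. Our main bootstrap assumption is this rate of scattering.

The $L^4$ estimate alone gives $T^{-1/2+2\delta}$, which just fails. The missing gain comes from the identity
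\begin{equation}\label{eq:null}
t\,j\times b=-z\times b,\qquad z=x_3b-tj,
\end{equation}
which plays the role of the null gauge condition for Schr\"odinger equations \cite{Tsu94}. A corrected version of $z$ solves an equation to which the energy estimate applies. The main error terms carry a vertical derivative on one input, and such terms have no space-time resonances at nonzero frequencies.

Section~\ref{sec:disp} proves Theorem~\ref{thm:disp}, and Section~\ref{sec:nl} proves Theorem~\ref{thm:main}. Three technical lemmas are proved in the appendix.

\section{Preliminaries}

Throughout, $x=(x_h,x_3)$, $\|\cdot\|_p$ is the norm of $L^p(\R^3)$, and
\[
\tau=1+t,\qquad m(t,x)=\tau^{-1}\jb{x_3/\tau}^{-2}.
\]
For $\lambda\in2^\Z$, $P_\lambda$ is a radial Littlewood--Paley projection to $\lambda/2\le r\le2\lambda$.

We use two elementary weighted estimates. By Plancherel's theorem and the Leibniz rule,
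\begin{equation}\label{eq:mult}
|\nabla^i\fm|\lesssim R^i\ \ (i\le n)\quad\Longrightarrow\quad\|\jb{x/R}^n\fm(D)u\|_2\lesssim\|\jb{x/R}^nu\|_2 .
\end{equation}
By Sobolev interpolation on unit cubes, uniformly in $T\ge1$,
\begin{equation}\label{eq:wint}
\|\jb{x/T}^i\nabla^lu\|_2\lesssim\|\jb{x/T}^Mu\|_2+\|u\|_{H^M},\qquad i+l\le M .
\end{equation}

The letter $Z$ denotes one of the operators
\[
\p_1,\quad\p_2,\quad\p_3,\quad S=2t\p_t+S_0,\quad\Theta=\Theta_0-e_3\times .
\]
We write $Z^a$ for a word of length $|a|$ and $|Z^{\le n}u|=\sum_{|a|\le n}|Z^au|$, and we define $|\nabla^{\le n}u|$ in the same way. These operators span a Lie algebra and preserve divergence-free fields. They commute with $t\p_t$, with dilations of time, and with the map $g(t)\mapsto U(t)g(t)$.

For divergence-free $u$ and $v$ put
\[
L=\p_t+\p_3\curl,\qquad\cN(u,v)=\curl(\curl u\times v)=v\cdot\nabla\curl u-\curl u\cdot\nabla v .
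\]
We have $LS=(S+2)L$ and $(S+2)\cN(u,v)=\cN(Su,v)+\cN(u,Sv)$. The same holds for the other fields without the constant $2$. Hence a solution of \eqref{eq:nl} satisfies
\begin{equation}\label{eq:Zb}
LZ^ab+\sum\cN(Z^{a'}b,Z^{a''}b)=0,
\end{equation}
where the sum runs over the splittings of $a$ into two complementary subwords. We also note that $\cN(b,b)=\curl\dive(b\otimes b)$.

The following forms of the Landau--Kolmogorov and Moser inequalities are proved in the appendix.

\begin{lemma}\label{lem:int}
Let $u,v$ be sufficiently regular and decaying fields on $[0,T]\times\R^3$. The following hold uniformly in $T>0$.
\begin{enumerate}
\item[(i)] Let $0\le\alpha\le1$. If $\|u(t)\|_2\le A_0\tau^{-\alpha}$ and $\|Z^{\le n}u(t)\|_2\le A_1\tau^2$ on $[0,T]$, then for $i\le n$
\[
\|Z^{\le i}u(t)\|_2\lesssim(A_0\tau^{-\alpha})^{1-i/n}(A_1\tau^2)^{i/n}.
\]
\item[(ii)] For $i+l\le n$, with all norms taken on $[0,T]\times\R^3$,
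\begin{multline*}
\big\|m^{-1/2}|Z^{\le i}u||Z^{\le l}v|\big\|_{L^2}\\
\lesssim\|u/m\|_{L^\infty}\|m^{1/2}Z^{\le n}v\|_{L^2}+\|v/m\|_{L^\infty}\|m^{1/2}Z^{\le n}u\|_{L^2}.
\end{multline*}
With $\nabla$ in place of $Z$, this holds at each fixed time.
\end{enumerate}
\end{lemma}

Finally, we recall three standard facts on oscillatory integrals; see \cite[Chapter VIII]{Ste93} and \cite[Section 7.7]{Hor}.
\begin{itemize}
\item If $\Psi$ and $a$ range over bounded sets of smooth functions, $a$ has fixed compact support in $\R^d$, and $|\det\nabla^2\Psi|\gtrsim1$ there, then $\int e^{i(x\cdot\xi-t\Psi)}a\,d\xi=O(t^{-d/2})$ uniformly in $x$.
\item Near a nondegenerate critical point that depends smoothly on parameters, the integral equals $t^{-d/2}$ times the exponential at the critical point times an amplitude. This amplitude is bounded together with its parameter derivatives.
\item If $|G^{(l)}|\ge d>0$ on an interval $I$ and $l\ge2$, then van der Corput's lemma gives $|\int_Ie^{i(xk-tG)}a\,dk|\lesssim(td)^{-1/l}(\|a\|_{L^\infty}+\|a'\|_{L^1})$.
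\end{itemize}

\section{Proof of dispersive estimates}\label{sec:disp}

We expand $\hat g$ in a Fourier series and move the angular oscillation into the phase. This leads to the kernels
\[
K(t,x)=\int e^{i(x\cdot\xi-t\sigma(\xi)+n\cdot\omega)}a(\xi)\,d\xi,\qquad a\in C_c^\infty(\{\tfrac14\le r\le4\}),\quad n\in\R^3 .
\]

\begin{lemma}\label{lem:ker}
There is $c_0>0$ such that the following hold for $t\ge2$, $|n|\le c_0t$ and $\|a\|_{C^2}\le1$.
\begin{enumerate}
\item[(i)] If $|\theta|\ge\frac23$ on $\supp a$, then $\|K\|_\infty\lesssim t^{-3/2}$.
\item[(ii)] If $n$ is parallel to $e_3$, then
\[
\|K\|_\infty\lesssim t^{-1},\qquad\|\p_3K\|_\infty\lesssim t^{-4/3},\qquad\|K\|_4\lesssim t^{-3/4}\log t .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:disp}]
Since $\sigma$ is odd, it suffices to treat $e^{-it\sigma(D)}$ with $t\ge0$. In the fixed-time bounds we may assume $t\ge2$, by Bernstein's inequality.

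\textbf{Proof of \eqref{d:a} and \eqref{d:e}.} Fix $\omega$ and let $g_\omega(r)=r^2\hat g(r\omega)$. Since $\sigma=\theta r^2$, the dispersive estimate for the one-dimensional Schr\"odinger equation and the trivial bound give
\[
\Big|\int e^{i(rx\cdot\omega-t\theta r^2)}g_\omega\,dr\Big|\lesssim\jb{t\theta}^{-1/2}\|g_\omega\|_{L^2}^{1/2}\|g_\omega\|_{H^1}^{1/2}.
\]
Now \eqref{d:a} follows from H\"older's inequality and $\int_{\mathbb S^2}\jb{t\theta}^{-1}d\omega\lesssim t^{-1}\log t$. The same argument applies if $\hat g$ is supported in $\frac14\le r\le4$.

By Lemma~\ref{lem:ker}(ii) with $n=0$ and interpolation with $L^2$, the operator $\p_3^2e^{-it\sigma(D)}$, localized to $r\sim1$, maps $L^{4/3}$ to $L^4$ with norm $O(|t|^{-2/3})$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality give \eqref{d:e}.

\textbf{Proof of \eqref{d:b}--\eqref{d:d}.} Normalize $\|g\|_{Y_R}=1$. We call a part $u'$ of $u$ a \emph{remainder} if
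\[
\|u'\|_2\lesssim1,\qquad\|u'\|_\infty\lesssim t^{-1/2+\delta}\min(1,R/t).
\]
A remainder satisfies \eqref{d:b}, \eqref{d:c} and \eqref{d:d}. To see this, bound the minimum by $(R/t)^{1/2+\delta}$, $R/t$ and $(R/t)^{5/6}$ respectively, and use $\|u'\|_4^2\le\|u'\|_2\|u'\|_\infty$ and Bernstein's inequality.

By a partition of unity in $\theta$ there are two cases. Suppose first that $|\theta|\le\frac45$ on $\supp\hat g$. Let $\varphi$ be the azimuthal angle, and expand in the coordinates $(\log r,\varphi,\theta)\in[-\pi,\pi]^3$:
\[
\hat g=a(\xi)\sum_{l\in\Z^2,\,n\in\Z}c_{l,n}e^{i(l_1\log r+l_2\varphi)}e^{in\theta},\qquad\sum\jb l^8\jb{n/R}^2|c_{l,n}|^2\lesssim1 .
\]
Here $a$ is a fixed cutoff supported away from the axis. The sum $g'$ of the terms with $|n|>c_0t$ satisfies $\|g'\|_2+\|S_0g'\|_2\lesssim\min(1,R/t)$, so by \eqref{d:a} it produces a remainder. Each of the other terms produces a kernel as in Lemma~\ref{lem:ker}(ii), with an amplitude of $C^2$ norm $O(\jb l^2|c_{l,n}|)$. By Cauchy--Schwarz $\sum\jb l^2|c_{l,n}|\lesssim R^{1/2}$, and the three estimates follow.

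Suppose next that $\pm\theta\ge\frac34$ on $\supp\hat g$. We expand in $(\log r,\omega_1,\omega_2)$:
\[
\hat g=a(\xi)\sum_{l\in\Z,\,n\in\Z^2}c_{l,n}e^{il\log r}e^{in\cdot\omega_h},\qquad\sum\jb l^8\jb{n/R}^2|c_{l,n}|^2\lesssim1,
\]
with $a$ supported in $\pm\theta\ge\frac23$. The terms with $|n|>c_0t$ produce a remainder as before. So do the other terms, by Lemma~\ref{lem:ker}(i) and
\[
\sum_{l,\,|n|\le c_0t}\jb l^2|c_{l,n}|\lesssim\Big(\sum_{|n|\le c_0t}\jb{n/R}^{-2}\Big)^{1/2}\lesssim\min\big(t,R\sqrt{\log t}\big).\qedhere
\]
\end{proof}

\subsection{Bounds on the kernels}
We now prove Lemma~\ref{lem:ker}. An amplitude $a$ acts by convolution with $\check a$, and $\|\check a\|_1\lesssim\|a\|_{C^2}$. So it suffices to treat a fixed smooth cutoff $a$ with slightly larger support. We may assume that $t$ is large. Put $\Psi=\sigma-(n/t)\cdot\omega$.

We have $\nabla^2\sigma=\theta(I-\omega\otimes\omega)+e_3\otimes\omega+\omega\otimes e_3$, and hence
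\[
\det\nabla^2\sigma=\theta(3\theta^2-1).
\]
Since $\frac23>\frac1{\sqrt3}$, part (i) follows for small $c_0$. In part (ii), $\Psi=\xi_3h(r)$ with $h(r)=r-\beta/r$ and $|\beta|\le c_0$.

\textbf{Near the plane $\xi_3=0$.} Let $q_0$ be a small constant. For dyadic $q$ with $t^{-1}\lesssim q\le q_0$, let $K_q$ be the smooth piece of $K$ where $|\xi_3|\sim q$. The lowest piece covers all of $|\xi_3|\lesssim t^{-1}$. With $\xi_3=qk$,
\[
t\Psi=tq\cdot k\,h\big(\sqrt{|\xi_h|^2+q^2k^2}\big).
\]
For small $q_0$ and $c_0$, the factor multiplying $tq$ is a small smooth perturbation of $k|\xi_h|$, whose Hessian in $(\xi_h,k)$ has determinant $-k/|\xi_h|$. Therefore
\[
\|K_q\|_\infty\lesssim q(tq)^{-3/2},\qquad\|\p_3K_q\|_\infty\lesssim q^2(tq)^{-3/2},\qquad\|K_q\|_2\lesssim q^{1/2}.
\]
For the lowest piece these bounds are trivial. They imply $\|K_q\|_4\lesssim t^{-3/4}$, and summation over $q$ gives the bounds in (ii).

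\textbf{Away from the plane $\xi_3=0$.} By a finite partition of unity, we may assume that $a$ is supported in a small neighborhood of a point $\xi^0$ with $\xi_3^0\ne0$. Write $k=\xi_3$ and $y=x_h/t$. The Hessian of $\sigma$ in $\xi_h$ has the nonzero eigenvalues $\theta$ and $\theta^3$. For $y$ in a small neighborhood $V$ of $\nabla_h\sigma(\xi^0)$, stationary phase in $\xi_h$ gives
\[
K=t^{-1}\int_Ie^{i(x_3k-tG(k,y,\beta))}\tilde a(k,y,\beta,t)\,dk,\qquad|\tilde a|+|\p_k\tilde a|\lesssim1,
\]
where $I$ is a short interval and $G$ is smooth. If $\supp a$ and $c_0$ are small enough, then for $y\notin V$ the $\xi_h$ integral is $O((t\jb y)^{-10})$. That region is negligible in $L^\infty$, and also in $L^4$ by the Hausdorff--Young inequality in $x_3$.

For $\beta=0$ the critical point solves $y=k\xi_h/r$. This gives $G=k\sqrt{k^2-|y|^2}$ and
\[
\p_k^2G=\frac{k(2k^2-3|y|^2)}{(k^2-|y|^2)^{3/2}},\qquad\p_k^3G=\frac{3|y|^4}{(k^2-|y|^2)^{5/2}} .
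\]
These never vanish together. After shrinking $I$, $V$ and $c_0$, one of the bounds $|\p_k^2G|\gtrsim1$ and $|\p_k^3G|\gtrsim1$ holds throughout. Van der Corput's lemma gives $|K|+|\p_3K|\lesssim t^{-4/3}$.

For the $L^4$ bound, fix $y\in V$. Split $I$ into the sets where $|\p_k^2G|\sim d$, for dyadic $t^{-1}\lesssim d\lesssim1$, with the lowest set covering $|\p_k^2G|\lesssim t^{-1}$. Each set consists of at most two intervals of length $O(d)$. Its contribution to the $k$ integral is $O((td)^{-1/2})$ in $L^\infty_{x_3}$ and $O(d^{1/2})$ in $L^2_{x_3}$, hence $O(t^{-1/4})$ in $L^4_{x_3}$. We sum over $d$ and integrate over $x_h\in tV$ to obtain
\[
\|K\|_4\lesssim t^{-1}\,t^{1/2}\,t^{-1/4}\log t .
\]
This proves Lemma~\ref{lem:ker}.\qed

\section{Nonlinear whistler waves}\label{sec:nl}

Quadratic interactions of whistlers have the phases
\[
\Phi(\xi,\eta)=\pm\sigma(\xi)\pm\sigma(\eta)\pm\sigma(\xi-\eta),
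\]
with independent signs. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:res}
There are $c>0$ and $A\ge1$ such that for $0<\mu\le1$,
\[
|\Phi|+|\nabla_\eta\Phi|\ge c\mu^A
\]
whenever $|\eta_3|,|\xi-\eta|,|\xi|\ge\mu$ and $|\eta|,|\xi-\eta|\le\mu^{-1}$.
\end{lemma}

We fix the parameters in the following order. First,
\[
\kappa=\frac1{1000A},\qquad\gamma=\frac\kappa{30}.
\]
Next, $N\ge100$ is large depending on $\gamma$, and $M=4N$. We may assume $\delta\le\min(\frac\gamma{100},\frac1{8M})$. Then $\eps_1$ is small depending on $M$ and $\delta$, and finally $\eps_0\ll\eps_1$. Implicit constants never depend on $\eps$ or on time.

\subsection{Energy estimates}
The following linear estimate recovers the lost derivative at the price of slow growth.

\begin{lemma}\label{lem:en}
Let $C_0\ge1$, and let $\eps_1$ be small depending on $C_0$ and $\delta$. Assume $\dive b=0$ and $|\nabla^{\le2}b|\le\eps_1m$ on $[0,T]$. Let $w\in C([0,T];H^3)\cap C^1([0,T];H^1)$ be a finite family of real divergence-free fields with
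\[
\p_tw+(e_3+b)\cdot\nabla\curl w=G+F,
\]
where
\begin{equation}\label{eq:G}
\int_0^t\!\!\int m^{-1}|G|^2\le C_0\eps_1^2\int_0^t\!\!\int m|\nabla^{\le1}w|^2\qquad\text{for all }t\le T .
\end{equation}
Then
\[
\|w(t)\|_{H^{1/2}}\lesssim\tau^\delta\|w(0)\|_{H^{1/2}}+\int_0^t\Big(\frac\tau{1+s}\Big)^\delta\|F(s)\|_{H^{1/2}}\,ds .
\]
\end{lemma}

\begin{proof}
Let $y=\curl w$, $\cD=\int m|\nabla^{\le1}w|^2$, and
\[
\mathcal E=\eps_1\cD+\|m^{-1/2}G\|_2\cD^{1/2}+\|F\|_{H^{1/2}}\|w\|_{H^{1/2}} .
\]

\textbf{The $H^{1/2}$ energy.} Define
\[
\cA w(x)=w(x)+{\rm p.v.}\int_{|x'|\le1}\frac{w(x)-w(x+x')}{|x'|^4}\,dx' .
\]
This is a Fourier multiplier with symbol comparable to $\jb\xi$. Its kernel is supported in the unit ball, and $m$ varies by a bounded factor on unit balls. A partition into cubes therefore gives $\int m|\cA w|^2\lesssim\cD$. By Taylor's formula,
\begin{align*}
[b_k,\cA]y(x)={}&\nabla b_k(x)\cdot{\rm p.v.}\int_{|x'|\le1}\frac{x'}{|x'|^4}\,y(x+x')\,dx'\\
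&+O\Big(\eps_1m(t,x)\int_{|x'|\le1}\frac{|y(x+x')|}{|x'|^2}\,dx'\Big).
\end{align*}
The first integral is a truncated Riesz transform, and the second has an integrable kernel. The same partition gives $\int|y|\,|[b_k,\cA]y|\lesssim\eps_1\cD$.

The operator $\p_3\curl$ is skew-adjoint and commutes with $\cA$. Moreover, $b\cdot\nabla y=\curl(y\times b)+y\cdot\nabla b$, and by antisymmetry
\[
\jb{\cA w,\curl(y\times b)}=\jb{\cA y,y\times b}=\tfrac12\sum\epsilon_{ilk}\jb{[b_k,\cA]y_i,y_l}.
\]
Hence $|\frac d{dt}\jb{\cA w,w}|\lesssim\mathcal E$.

\textbf{A weighted helicity.} Let $\phi=\arctan(x_3/\tau)$, so that $\p_3\phi=m$, and let $H=\int\phi\,w\cdot y$. Since $\|\phi\|_{W^{1,\infty}}+\tau\|\p_t\phi\|_{W^{1,\infty}}\lesssim1$, we have $|H|\lesssim\|w\|_{H^{1/2}}^2$ and
\[
\frac{dH}{dt}=\int\p_tw\cdot(2\phi y+m\,e_3\times w)+O(\tau^{-1}\|w\|_{H^{1/2}}^2).
\]
As $\curl y=-\Delta w$, the term $-\p_3y$ of $\p_tw$ contributes
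\[
\int\phi\,(w\cdot\p_3\Delta w-y\cdot\p_3y)=\int m\big(\tfrac12|y|^2+\tfrac12|\nabla w|^2+|\p_3w|^2\big)-\tfrac12\int\p_3^2m\,|w|^2 .
\]
The term $-b\cdot\nabla y$ contributes
\[
\int mb_3|y|^2+\int y\cdot(b\cdot\nabla)(m\,e_3\times w)=O(\eps_1\cD).
\]
The terms $G$ and $F$ contribute $O(\mathcal E)$. Since $m+|\p_3^2m|\lesssim\tau^{-1}$, we get
\[
\frac{dH}{dt}\ge c_1\cD-C\tau^{-1}\|w\|_{H^{1/2}}^2-C\mathcal E\qquad\text{for some }c_1>0 .
\]

\textbf{Conclusion.} For small $\rho>0$, the energy $E=\jb{\cA w,w}-\rho H$ is comparable to $\|w\|_{H^{1/2}}^2$, and $E'+c_1\rho\cD\le C\rho\tau^{-1}E+C\mathcal E$. We integrate in time and use \eqref{eq:G}. If $\sqrt{C_0}\,\eps_1\ll\rho$, all terms containing $\cD$ are absorbed, and
\[
E(t)\le E(0)+\int_0^t\Big(\frac{C\rho}{1+s}E+C\|F\|_{H^{1/2}}E^{1/2}\Big)ds .
\]
Choose $C\rho\le2\delta$ and apply Gr\"onwall's inequality.
\end{proof}

We apply this to the family $w=(Z^ab)_{|a|\le n}$. By \eqref{eq:Zb}, it solves the equation of Lemma~\ref{lem:en} with $F=0$ and
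\[
|G|\lesssim\sum_{i+l\le n-1}|Z^{\le i}Zb|\,|Z^{\le l}\nabla^2b|+\sum_{i+l\le n}|Z^{\le i}\nabla b|\,|Z^{\le l}\nabla b| .
\]
Lemma~\ref{lem:int}(ii), applied to the pairs $(Zb,\nabla^2b)$ and $(\nabla b,\nabla b)$, shows that
\begin{equation}\label{eq:moser}
|Z^{\le2}b|\le\eps_1m\quad\Longrightarrow\quad\eqref{eq:G}\text{ holds with }C_0=C_0(n).
\end{equation}
The same is true with $\nabla$ in place of $Z$. This leads to the following local result, proved in the appendix.

\begin{lemma}\label{lem:loc}
Let $b_0$ be as in Theorem~\ref{thm:main}. There are $T_{\max}\in(0,\infty]$ and a solution of \eqref{eq:nl} on $[0,T_{\max})$, unique in $CH^M\cap L^\infty_{\rm loc}X$, such that $|\nabla^{\le2}b|\le\eps_1m$ and
\begin{equation}\label{eq:top}
\|b(t)\|_{H^{M+1/2}}+\|\jb{x/\tau}^Mb(t)\|_2\lesssim\eps\tau^\delta .
\end{equation}
If $T_{\max}<\infty$, then $\|m^{-1}\nabla^{\le2}b(t)\|_\infty\to\eps_1$ as $t\to T_{\max}$.
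\end{lemma}

\subsection{Decay from the rate of scattering}
Let $f(t)=U(-t)b(t)$ and $T_*<T_{\max}$. We make the bootstrap assumptions that, for $0\le s\le t\le T_*$,
\begin{align}
|Z^{\le2}b|&\le\eps_1m,\label{H1}\\
\|f(t)-f(s)\|_{\dot H^{-1}}&\le\eps(1+s)^{-1/2-\gamma},\label{H2}\\
\|\p_tf(t)\|_{\dot H^{-2}}&\le\eps\tau^{-3/2+\gamma/8}.\label{H3}
\end{align}
Until the bootstrap is closed, all times lie in $[0,T_*]$.

Use the equation to eliminate time derivatives. Then $Z^ab$ is a sum of products of a polynomial in $(t,x)$ of degree at most $|a|$ and at most $|a|+1$ factors $\nabla^ib$ with $i\le2|a|$. Since $M=4N$, \eqref{eq:wint} and \eqref{eq:top} show that $Z^{\le N}b$ has the regularity and decay needed in Lemmas~\ref{lem:int} and~\ref{lem:en}. They also give $\|Z^{\le N}b(0)\|_{H^{1/2}}\lesssim\eps$ and the first of the bounds
\begin{equation}\label{eq:ZN}
\|\jb{x/\tau}^NZ^{\le8}b\|_2\lesssim\eps\tau^9,\qquad\|Z^{\le N}b\|_2\lesssim\eps\tau^\delta .
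\end{equation}
The second follows from \eqref{H1}, \eqref{eq:moser} and Lemma~\ref{lem:en}.

We first add weights and vector fields to \eqref{H2} and \eqref{H3}. For $\frac12\le\varrho\le1$ let $d_\varrho(t)=f(t)-f(\varrho t)$, and put
\[
R_\lambda(T)=T\jb\lambda+\lambda^{-1},\qquad a_\lambda=\lambda^{7/8}\jb\lambda^{-20}.
\]

\begin{lemma}\label{lem:up}
Let $(G,\alpha)$ be one of $(d_\varrho,\frac12+\gamma)$, $(t\p_tf,\frac12-\frac\gamma8)$ and $(f,0)$. Then
\[
\|\jb{x/R_\lambda(\tau)}^3Z^{\le6}P_\lambda G(t)\|_2\lesssim\eps a_\lambda\tau^{-\alpha+\gamma/8}.
\]
\end{lemma}

\begin{proof}
By \eqref{H2}, \eqref{H3} and Hardy's inequality $\|b_0\|_{\dot H^{-1}}\lesssim\||x|b_0\|_2$,
\[
\|P_\lambda G\|_2\lesssim\eps\lambda\jb\lambda\tau^{-\alpha}.
\]
Next, $Z^aP_\lambda$ is a sum of terms $\tilde P_\lambda Z^{a'}$, where $|a'|\le|a|$ and $\tilde P_\lambda$ is a multiplier of the same type as $P_\lambda$. Moreover,
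\[
Z^af=U(-t)Z^ab,\qquad Z^a(t\p_tf)=-tU(-t)\sum\cN(Z^{a'}b,Z^{a''}b),
\]
and the symbol of $\tilde P_\lambda U(-t)$ satisfies \eqref{eq:mult} with $R=R_\lambda(\tau)$. So \eqref{eq:ZN} and Sobolev embedding give
\[
\|Z^{\le N-2}P_\lambda G\|_2\lesssim\eps\tau^2,\qquad\|\jb{x/R_\lambda(\tau)}^NZ^{\le6}P_\lambda G\|_2\lesssim\eps\tau^{11}.
\]
With $\vartheta=40/(N-2)$, Lemma~\ref{lem:int}(i) yields
\[
\|Z^{\le6}P_\lambda G\|_2\lesssim\jb\lambda^{-34}\|Z^{\le40}P_\lambda G\|_2\lesssim\eps\lambda^{1-\vartheta}\jb\lambda^{-33}\tau^{-\alpha+3\vartheta}.
\]
We combine this with the weighted bound by H\"older's inequality, with exponents $1-\frac3N$ and $\frac3N$. All losses in the exponents are $O(1/N)$, so the claim holds for large $N$.
\end{proof}

The field $S$ contains a time derivative, while Theorem~\ref{thm:disp} requires powers of $S_0$. We pass from one to the other by averaging in time. Fix $0\le\chi\in C_c^\infty((\frac12,1))$ with integral one, and set
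\[
\overline G(t)=\int\chi(\varrho)G(\varrho t)\,d\varrho .
\]
Averaging commutes with every $Z$, and integration by parts gives
\begin{equation}\label{eq:avg}
S_0\overline G(t)=\overline{SG}(t)+2\int(\varrho\chi)'(\varrho)\,G(\varrho t)\,d\varrho .
\end{equation}

\begin{prop}\label{prop:dec}
Let $c_\lambda=\lambda^{1/8}\jb\lambda^{-12}$. For $0\le t'\le t$,
\begin{align}
|Z^{\le2}P_\lambda b|&\lesssim\eps c_\lambda m,\label{D1}\\
\|P_\lambda b(t)\|_4+\|P_\lambda U(t)\overline f(t')\|_4&\lesssim\eps c_\lambda\tau^{-3/4+\delta},\label{D2}\\
\|\p_3P_\lambda U(t)\overline f(t')\|_\infty&\lesssim\eps c_\lambda\tau^{-4/3+\delta}(1+t')^{1/3}.\label{D3}
\end{align}
\end{prop}

\begin{proof}
Let $|a|\le2$. We write $Z^aP_\lambda b=U(t)Z^aP_\lambda\overline f+U(t)Z^aP_\lambda(f-\overline f)$.

\textbf{The averaged profile.} Let $t_i=2^{-i}t'$, and let $n\ge0$ be the first index with $t_n\le1$. Then
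\[
(Z^aP_\lambda\overline f)(t')=(Z^aP_\lambda\overline f)(t_n)+\sum_{i<n}(Z^aP_\lambda\overline{d_{1/2}})(t_i).
\]
Let $g$ be the term evaluated at $t_i$, and let $T=1+t_i\le\tau$. Lemma~\ref{lem:up} and repeated use of \eqref{eq:avg} give
\[
\|g\|_*:=\sum_{k+l\le4}\|\jb{x/R_\lambda(T)}^3S_0^k\Theta_0^lg\|_2\lesssim\eps a_\lambda T^{-1/2-7\gamma/8}.
\]
By \eqref{eq:mult}, the same holds for $\Pi_\pm g$. We rescale to unit frequency and apply Theorem~\ref{thm:disp} with $R=\lambda R_\lambda(T)\lesssim T\jb\lambda^2$:
\begin{align*}
\|U(t)g\|_\infty&\lesssim\lambda^{3/2}\jb{\lambda^2t}^{-1}(T\jb\lambda^2)^{1/2+\delta}\|g\|_*,\\
\|U(t)g\|_4&\lesssim\lambda^{3/4}\jb{\lambda^2t}^{-3/4+\delta}(T\jb\lambda^2)^{1/2}\|g\|_*,\\
\|\p_3U(t)g\|_\infty&\lesssim\lambda^{5/2}\jb{\lambda^2t}^{-4/3+\delta}(T\jb\lambda^2)^{5/6}\|g\|_* .
\end{align*}
Since $\jb{\lambda^2t}\gtrsim\min(1,\lambda^2)\tau$, summation over $i$ gives \eqref{D3} and the bound for $\overline f$ in \eqref{D2}.

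So far we have used only one of the three powers of the weight in $\|g\|_*$. The other two provide the decay in $x_3$. Indeed,
\[
\frac{x_3}\tau\,e^{\mp it\sigma(D)}=e^{\mp it\sigma(D)}\,\frac{x_3\pm t(\p_{\xi_3}\sigma)(D)}\tau .
\]
The last operator preserves the frequency support. It costs one power of $\jb{x/R_\lambda(T)}$ and a factor $\jb\lambda+(\lambda\tau)^{-1}$, and so do its commutators with $S_0$ and $\Theta_0$. For $0\le p\le1$,
\begin{equation}\label{eq:lam}
\lambda^{3/2}\jb{\lambda^2t}^{-p}\big(\jb\lambda+(\lambda\tau)^{-1}\big)^2\lesssim\lambda^{-1/2}\jb\lambda^4\tau^{-p}.
\end{equation}
Taking $p=1$, we find $\|\jb{x_3/\tau}^2U(t)g\|_\infty\lesssim\eps c_\lambda\tau^{-1}T^{\delta-7\gamma/8}$. This is summable over $i$. With $t'=t$ it gives the bound in \eqref{D1} for the averaged part.

\textbf{The difference.} Now let $g=Z^aP_\lambda(f-\overline f)(t)=\int\chi(\varrho)Z^aP_\lambda d_\varrho(t)\,d\varrho$. We have $S_0=S-2t\p_t$ and $t\p_td_\varrho=(t\p_tf)(t)-(t\p_tf)(\varrho t)$. Hence Lemma~\ref{lem:up} gives
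\begin{align*}
\|\jb{x/R_\lambda(\tau)}^3g\|_2&\lesssim\eps a_\lambda\tau^{-1/2-7\gamma/8},\\
\|\jb{x/R_\lambda(\tau)}^3S_0g\|_2&\lesssim\eps a_\lambda\tau^{-1/2+\gamma/4}.
\end{align*}
We apply \eqref{d:a}, treat the weight as above, and use \eqref{eq:lam} with $p=\frac12-\delta$:
\[
\|\jb{x_3/\tau}^2U(t)g\|_\infty\lesssim\eps c_\lambda\tau^{-1+\delta-5\gamma/16}\lesssim\eps c_\lambda\tau^{-1}.
\]
This completes \eqref{D1}. Interpolation with the $L^2$ bound for $g$ completes \eqref{D2}.
\end{proof}

We sum over $\lambda$ and use $\p_tf=-U(-t)\curl\dive(b\otimes b)$ to obtain
\begin{equation}\label{eq:cons}
\begin{gathered}
|Z^{\le2}b|\lesssim\eps m,\qquad\|b\|_{W^{3,\infty}}\lesssim\eps\tau^{-1},\qquad\|b\|_{W^{9,4}}\lesssim\eps\tau^{-3/4+\delta},\\
\|\p_tf\|_{H^7}+\|\p_tf\|_{\dot H^{-2}}\lesssim\eps^2\tau^{-3/2+2\delta}.
\end{gathered}
\end{equation}
This improves \eqref{H1} and \eqref{H3}. It remains to improve \eqref{H2}.

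\subsection{Products with a vertical derivative}
A \emph{vertical product} is an expression
\[
Q=\big(\p_3\fm_1(D)b_i\big)\big(\fm_2(D)b_k\big),
\]
where $\fm_1$ and $\fm_2$ are smooth on $\R^3\setminus\{0\}$ and homogeneous with degrees in $[0,4]$.

\begin{prop}\label{prop:bil}
For every vertical product $Q$ and $1\le T\le t\le2T$,
\[
\Big\|\nabla\int_T^te^{\pm is\sigma(D)}Q(s)\,ds\Big\|_2\lesssim\eps^2T^{-1/2-3\gamma}.
\]
\end{prop}

\begin{proof}
\textbf{Reduction to free waves.} Let $T_1=T^{9/10}$, $T_2=T^{29/30}$ and $b^{(l)}(s)=U(s)\overline f(T_l)$. For $s\in[T,t]$,
\[
b(s)-b^{(l)}(s)=U(s)\int_{T_l/2}^s\chi_l(s')\,\p_tf(s')\,ds',
\]
where $0\le\chi_l\le1$ does not depend on $s$. Rescaling \eqref{d:e} to frequency $\lambda$ gives the constant $\lambda^{13/12}$, so $\|\p_3e^{\pm is\sigma(D)}g\|_{L^3L^4}\lesssim\|g\|_{H^2}$. By Minkowski's inequality and \eqref{eq:cons}, on $[T,t]$ we have
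\[
\|b-b^{(l)}\|_{L^\infty H^7}+\|\p_3\fm_1(D)(b-b^{(l)})\|_{L^3W^{1,4}}\lesssim\eps T_l^{-1/2+2\delta}.
\]
Replace $b$ by $b^{(1)}$ in the first factor of $Q$. By \eqref{D2}, the error in $L^1H^1$ is at most a constant times
\[
\eps^2\,T^{2/3}\,T_1^{-1/2+2\delta}\,T^{-3/4+\delta}\le\eps^2T^{-1/2-1/30+3\delta}.
\]
Then replace $b$ by $b^{(2)}$ in the second factor. By \eqref{D3}, this error is at most a constant times
\[
\eps^2\,T\cdot T^{-4/3+\delta}\,T_1^{1/3}\,T_2^{-1/2+2\delta}\le\eps^2T^{-1/2-1/60+3\delta}.
\]
Both errors are acceptable.

\textbf{Cutoffs.} Let $\eta$ and $\xi-\eta$ be the frequencies of the first and second factor, and let $\mu=T^{-\kappa}$. We insert smooth cutoffs, one after another, to the region of Lemma~\ref{lem:res}. Each error is estimated by the $L^4$ bound \eqref{D2} for both factors, with the following gains.
\begin{itemize}
\item On $|\eta_3|\lesssim\mu$, the operator $\p_3$ has norm $O(\mu)$ on $L^4$.
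\item For input frequencies $\lambda\lesssim\mu$ or $\lambda\gtrsim\mu^{-1}$, we have $\sum c_\lambda\jb\lambda^6\lesssim\mu^{1/8}$.
\item On $|\xi|\lesssim\mu$, the outer gradient has norm $O(\mu)$ on $L^2$.
\end{itemize}
The total error is $O(\eps^2T^{-1/2+2\delta-\kappa/8})$, which is acceptable since $\kappa=30\gamma$.

We also insert a cutoff $\psi(s)$ supported in $[T,t]$, with $|\psi^{(n)}|\lesssim T_1^{-n}$ and $\psi=1$ on $[T,t]$ outside a set of measure $O(T_1)$. This costs $O(\eps^2T_1T^{-3/2+2\delta})$, which is again acceptable.

\textbf{Nonstationary phase.} The Fourier transform of what is left is a finite sum of terms
\[
O(\mu^{-1})\,\mathbf 1_{\{\mu\le|\xi|\le2/\mu\}}\iint e^{is\Phi(\xi,\eta)}\psi(s)\,g_1(\eta)\,g_2(\xi-\eta)\,d\eta\,ds .
\]
Here $g_l$ is the Fourier transform of a component of $\Pi_\pm\overline f(T_l)$, multiplied by the symbols and cutoffs. Since $\overline f(T_l)$ involves only times up to $T_2$, \eqref{eq:top} gives
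\[
\|\nabla^ng_l\|_2\lesssim\eps T^\delta\mu^{-5}(T_2/\mu)^n,\qquad n\le M .
\]
On the support, $|\nabla_\eta^n\Phi|\lesssim\mu^{-1}+\mu^{2-n}$ for $n\ge1$, and $|\Phi|+|\nabla_\eta\Phi|\ge\ell:=c\mu^A$.

We split the integral with a smooth function of $\Phi/\ell$. Where $|\Phi|\ge\ell/4$, each integration by parts in $s$ gains $(T_1\ell)^{-1}\lesssim T^{-1/40}$. Where $|\Phi|\le\ell/2$, we have $|\nabla_\eta\Phi|\ge\ell/2$, and each integration by parts in $\eta$ gains
\[
\frac1{T\ell}\Big(\frac{T_2}\mu+\frac1{\ell\mu}\Big)\lesssim T^{-1/30+3A\kappa}\le T^{-1/40}.
\]
After $200$ integrations by parts and Cauchy--Schwarz in $\eta$, the $L^2_\xi$ norm is $O(\eps^2T^{-4+2\delta}\mu^{-13})=O(\eps^2T^{-3})$.
\end{proof}

\subsection{The null structure}
Let $\curl^{-1}=(-\Delta)^{-1}\curl$ and
\[
J=\PP x_3-t\,(\curl-\p_3^2\curl^{-1}).
\]
For divergence-free $v$ we have $\curl(e_3\times v)=-\p_3v$, so $\PP(e_3\times v)=-\p_3\curl^{-1}v$. Also, $L(x_3v)=x_3Lv+\curl v+e_3\times\p_3v$. Together these give $LJv=JLv$.

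The field $z=x_3b-tj$ from \eqref{eq:null} has divergence $b_3$. Therefore
\begin{equation}\label{eq:z}
z=Jb+z_0-t\,\p_3z_1,\qquad z_0=\nabla\Delta^{-1}b_3,\qquad z_1=\p_3\curl^{-1}b .
\end{equation}
By \eqref{H2} and \eqref{eq:top}, $\|z_0\|_{H^3}\lesssim\eps\tau^\delta$. The map $b\mapsto z_1$ is a multiplier of degree zero.

\begin{prop}\label{prop:J}
We have $\|Jb(t)\|_2\lesssim\eps\tau^{1/2-3\gamma}$.
\end{prop}

\begin{proof}
Since $j\times j=b\times b=0$,
\[
x_3\,j\times b=j\times z,\qquad t\,j\times b=-z\times b .
\]
Put $\cB(v)=\curl\curl(v\times b)+\curl(j\times v)$. Using $x_3\curl v=\curl(x_3v)-e_3\times v$, we obtain the exact identity
\[
J\curl(j\times b)=\cB(z)-\PP\big(e_3\times(j\times b)\big)+t\,\p_3^2\PP(j\times b).
\]
By \eqref{eq:nl} and \eqref{eq:z}, it follows that $LJb+\cB(Jb)=F_0+tF_1$, where
\[
F_0=\PP\big(e_3\times(j\times b)\big)-\cB(z_0),\qquad F_1=\cB(\p_3z_1)-\p_3^2\PP(j\times b).
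\]
By \eqref{eq:cons},
\begin{equation}\label{eq:B}
\|\cB(v)\|_{H^1}\lesssim\eps\tau^{-1}\|v\|_{H^3},\qquad\|F_0\|_{H^1}\lesssim\eps^2\tau^{-1+\delta}.
\end{equation}

Consider a derivative of $F_1$ of order at most $3$. Keep one derivative outside the product and distribute the others. In the last term of $F_1$, the one kept outside is a $\p_3$. The result is a finite sum of bounded Fourier multipliers applied to gradients of vertical products. Define
\[
W(t)=\int_0^tU(t-s)\,sF_1(s)\,ds .
\]
We apply Proposition~\ref{prop:bil} on dyadic intervals, where an integration by parts in $s$ handles the factor $s$. On $[0,1]$ we use \eqref{eq:top}. This gives
\[
\|W(t)\|_{H^3}\lesssim\eps^2\tau^{1/2-3\gamma}.
\]

The field $w=Jb-W$ is divergence-free and solves $Lw+\cB(w)=F$ with $F=F_0-\cB(W)$. By \eqref{eq:B}, $\|F\|_{H^1}\lesssim\eps^2\tau^{-1/2-3\gamma}$. Since $\curl(w\times b)=b\cdot\nabla w-w\cdot\nabla b$,
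\[
\cB(w)=b\cdot\nabla\curl w-G,\qquad|G|\lesssim|\nabla^{\le2}b|\,|\nabla^{\le1}w|\le\eps_1m|\nabla^{\le1}w| .
\]
So Lemma~\ref{lem:en} applies, with $w(0)=\PP(x_3b_0)$. It gives $\|w(t)\|_{H^{1/2}}\lesssim\eps\tau^{1/2-3\gamma}$, which proves the claim.
\end{proof}

\subsection{Global time of existence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:null} and \eqref{eq:z},
\[
\p_tf=U(-t)\curl\big(t^{-1}(Jb+z_0)\times b-\p_3z_1\times b\big).
\]
The first product is $O(\eps^2t^{-3/2-3\gamma})$ in $L^2$ for $t\ge1$, by Proposition~\ref{prop:J} and \eqref{eq:cons}. The second is a sum of vertical products. For $1\le T\le t\le2T$, Proposition~\ref{prop:bil} and \eqref{eq:cons} therefore give
\begin{align*}
\|f(t)-f(T)\|_{H^{-1}}&\lesssim\eps^2T^{-1/2-3\gamma},\\
\|f(t)-f(T)\|_{\dot H^{-2}}&\lesssim\eps^2T^{-1/2+2\delta}.
\end{align*}
We use the first bound for $|\xi|\ge T^{-3\gamma/2}$ and the second for the remaining frequencies. Then we sum over dyadic intervals, using $\|\p_tf\|_{\dot H^{-1}}\lesssim\eps^2$ on $[0,1]$. This yields
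\begin{equation}\label{eq:fin}
\|f(t)-f(s)\|_{\dot H^{-1}}\lesssim\eps^2(1+s)^{-1/2-\gamma},\qquad0\le s\le t\le T_* .
\end{equation}

For small $\eps_0$, \eqref{eq:cons} and \eqref{eq:fin} improve each of \eqref{H1}--\eqref{H3} by a factor $\frac12$. The best constants in these three inequalities are continuous in $T_*$, and the inequalities are strict at $T_*=0$. So the improved bounds hold on $[0,T_{\max})$. In particular $|\nabla^{\le2}b|\le\frac12\eps_1m$, and Lemma~\ref{lem:loc} forces $T_{\max}=\infty$.

\textbf{Proof of (i) and (ii).} The decay estimates are contained in \eqref{eq:cons}. Interpolating \eqref{eq:fin} with the $H^7$ bound in \eqref{eq:cons} gives
\[
\|f(t)-f(s)\|_2\lesssim\eps^2(1+s)^{-1/2},\qquad s\le t .
\]
Interpolating this with \eqref{eq:top} gives $\|f(t)-f(T)\|_{H^M}\lesssim\eps T^{\delta-1/(4M+2)}$ for $1\le T\le t\le2T$. The exponent is negative. Hence $f(t)$ is $O(\eps)$ in $H^M$ and converges there to a limit $b_\infty$.

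\textbf{Proof of (iii).} Here constants may depend on $b_*$. Choose a Schwartz field $\psi(x_h)$ with $\hat\psi\in C_c^\infty(\R^2\setminus\{0\})$ and $\int b_*\cdot\psi\,dx=1$. Choose a Schwartz function $\vartheta$ with $\hat\vartheta\in C_c^\infty(\R)$ and $\vartheta(0)=1$. For $t\ge1$ let $\psi_t=\psi(x_h)\vartheta(x_3/t)$.

On the support of $\hat\psi_t$, the symbol of $U(t)$ is uniformly smooth in $(\xi_h,t\xi_3)$. Hence $\|U(t)\psi_t\|_1\lesssim t$, and
\[
|\jb{f(t),\psi_t}|=|\jb{b(t),U(t)\psi_t}|\lesssim t\|b(t)\|_\infty .
\]
Write $f(t)-b_0$ as a sum of increments $g$ over subintervals of $[T,2T]$, with $T\ge1$ dyadic, and over $[0,1]$, for which we set $T=1$. Only finitely many frequencies $\lambda$, independent of $t$, contribute to $\jb{g,\psi_t}$. For these, \eqref{eq:fin}, \eqref{eq:top} and \eqref{eq:mult} give
\[
\|P_\lambda g\|_2\lesssim\eps^2T^{-1/2-\gamma},\qquad\|\jb{x/T}^NP_\lambda g\|_2\lesssim\eps T^\delta .
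\]
By H\"older's inequality, $\|\jb{x/T}P_\lambda g\|_2\lesssim\eps^{3/2}T^{-1/2-\gamma/2}$. Also $\|\jb{x/T}^{-1}\psi_t\|_2\lesssim T^{1/2}$. Summing over $T$, we obtain $|\jb{f(t)-b_0,\psi_t}|\lesssim\eps^{3/2}$. Since $\jb{b_0,\psi_t}\to\eps$ as $t\to\infty$, the claim follows for small $\eps$.
\end{proof}

\appendix
\section{Technical Lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:int}]
If a finite nonnegative sequence satisfies $B_i^2\lesssim B_{i-1}B_{i+1}$ for $0<i<n$, then $B_i\lesssim B_0^{1-i/n}B_n^{i/n}$. We use this in both parts.

(i) Fix $t$ and let $\|u\|_\star=\sup_{s\le t}(1+s)\|u(s)\|_2$. The flows $e^{-\varsigma Z}$, $0\le\varsigma\le1$, are uniformly bounded in this norm. Note that $e^{-\varsigma S}u=u(e^{-2\varsigma}t,e^{-\varsigma}x)$ involves only earlier times. Taylor's formula in $\varsigma$ gives
\[
\|Zv\|_\star\lesssim\varsigma^{-1}\|v\|_\star+\varsigma\|Z^2v\|_\star,\qquad0<\varsigma\le1 .
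\]
Let $B_i=\|Z^{\le i}u\|_\star$. The choice $\varsigma=(B_{i-1}/B_{i+1})^{1/2}$ gives $B_i^2\lesssim B_{i-1}B_{i+1}$. Since $B_0\le A_0\tau^{1-\alpha}$ and $B_n\le A_1\tau^3$, the claim follows.

(ii) We may replace $\Theta$ by $\Theta_0$, as they differ by a constant matrix. On an interval of fixed length, the Gagliardo--Nirenberg inequality states that
\[
\|v\|_{W^{1,p}}^2\lesssim\|v\|_{L^{p_0}}\|v\|_{W^{2,p_1}},\qquad\frac2p=\frac1{p_0}+\frac1{p_1},\quad2\le p_1\le p_0\le\infty .
\]
The orbits of each $Z$ in $(0,T]\times\R^3$ are parametrized by lines, half-lines or circles. Cut them into arcs of parameter length $2\pi$. On each arc, $m$ and the density of Lebesgue measure in flow coordinates vary by a bounded factor. Apply the inequality on every arc, and then H\"older's inequality over the set of arcs. It follows that
\[
B_i(u)=\|m^{-1}Z^{\le i}u\|_{L^{2n/i}(m^3\,dx\,dt)}
\]
satisfies $B_i^2\lesssim B_{i-1}B_{i+1}$. We may assume $i+l=n$. Then the left side of (ii) is at most $B_i(u)B_l(v)$, which is $O(B_0(u)B_n(v)+B_0(v)B_n(u))$ by Young's inequality. If only translations occur, the argument works at a fixed time.
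\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:res}]
Let $\zeta=\xi-\eta$, and assume that $\eta_3\ne0$, $\zeta\ne0$ and $\xi\ne0$. We first show that $\nabla_\eta\Phi=0$ implies $\Phi\ne0$. Put
\[
p=|\eta|,\qquad q=|\zeta|,\qquad k=\eta_3,\qquad l=\zeta_3 .
\]
The third component of $\nabla\sigma(\eta)=pe_3+k\eta/p$ is positive. So $\nabla_\eta\Phi=0$ forces the last two signs in $\Phi$ to agree, and $\nabla\sigma(\eta)=\nabla\sigma(\zeta)=:v$. Then $\Phi=0$ would mean
\begin{equation}\label{eq:res}
|pk+ql|=|k+l|\,|\xi| .
\end{equation}

Suppose $kl\ge0$. The horizontal part of $v$ gives $k\eta_h/p=l\zeta_h/q$. Hence $\eta\cdot\zeta\ge0$ and $|\xi|>\max(p,q)$. Since $k+l\ne0$ and $|pk+ql|\le\max(p,q)|k+l|$, \eqref{eq:res} fails.

Suppose $kl<0$. If $p=q$, then $k\eta=l\zeta$, so $l=-k$ and $\xi=0$, which is excluded. So $p\ne q$. From $v_3=p+k^2/p$ and $|v|^2=p^2+3k^2$ we get $2p^2-3v_3p+|v|^2=0$, and $q$ solves the same equation. Thus $v_3=\frac23(p+q)$, and
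\[
3k^2=p(2q-p),\qquad3l^2=q(2p-q).
\]
Both numbers are positive, so $|p-q|<\min(p,q)$. These formulas also give
\[
3(k^2-l^2)=q^2-p^2\ne0,\qquad p^2k^2-q^2l^2=(k^2-l^2)(p-q)^2 .
\]
As $kl<0$, we have $|pk-ql|\ge\min(p,q)|k-l|$. Therefore
\[
|pk+ql|\le|k+l|\frac{(p-q)^2}{\min(p,q)}<|k+l|\,|p-q|\le|k+l|\,|\xi|,
\]
and \eqref{eq:res} fails again.

The region in the lemma is compact, so the minimum $e(\mu)$ of $|\Phi|+|\nabla_\eta\Phi|$ over it is positive. The function $e$ is nondecreasing, and it is semialgebraic by the Tarski--Seidenberg theorem. A positive semialgebraic function is asymptotic to a positive multiple of a rational power of $\mu$ as $\mu\to0$; see \cite[Appendix A.2]{Hor}. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loc}]
For $0<\nu\le1$, add $\nu\Delta^2b$ to the left side of \eqref{eq:nl}. The space $X$ is an algebra, and $\nabla^2e^{-\nu t\Delta^2}$ has norm $O((\nu t)^{-1/2})$ on $X$ for $t\le1$. A contraction argument gives a solution $b^\nu$, which is smooth for $t>0$ and continues as long as its $X$ norm stays bounded. Let $T_\nu\in(0,\infty]$ be maximal such that $b^\nu$ exists and
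\[
n_\nu(t):=\|m^{-1}\nabla^{\le2}b^\nu(t)\|_\infty<\eps_1\qquad\text{on }[0,T_\nu).
\]

\textbf{Uniform bounds.} We repeat the proof of Lemma~\ref{lem:en} for $w=\nabla^{\le M}b^\nu$, using \eqref{eq:moser} with $\nabla$ in place of $Z$. For small $\rho$, the new term in $E'$ is
\[
-2\nu\jb{\cA\Delta w,\Delta w}+O(\rho\nu\|w\|_{H^{5/2}}^2)\le C\nu E .
\]
Hence $\|b^\nu(t)\|_{H^{M+1/2}}\lesssim\eps\tau^\delta e^{C\nu t}$ on $[0,T_\nu)$.

With $B^\nu=e_3+b^\nu$ and $j^\nu=\curl b^\nu$, the local energy identity is
\[
\tfrac12\p_t|b^\nu|^2+\dive\big((j^\nu\times B^\nu)\times b^\nu\big)=-\nu\,b^\nu\cdot\Delta^2b^\nu .
\]
Let $\psi=\jb{x/T}^M$ with $T\ge1$. The operator $\psi\Delta^2\psi^{-1}$ equals $\Delta^2$ plus lower order terms with uniformly bounded smooth coefficients. Multiplying the identity by $\psi^2$ and using \eqref{eq:wint}, we get
\[
\frac d{dt}\|\psi b^\nu\|_2^2\lesssim T^{-1}\|\psi b^\nu\|_2\big(\|\psi b^\nu\|_2+\|b^\nu\|_{H^M}\big)+\nu\|\psi b^\nu\|_2^2 .
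\]
Gr\"onwall's inequality on $[0,t]$ with $T=1+t$ gives \eqref{eq:top} for $b^\nu$, with an additional factor $e^{C\nu t}$. In particular, $n_\nu(T_\nu)=\eps_1$ if $T_\nu<\infty$.

\textbf{The limit.} By these bounds, \eqref{eq:wint} and the equation, the functions $n_\nu$ are Lipschitz on bounded time intervals, uniformly in $\nu$. Also $n_\nu(0)\lesssim\eps\ll\eps_1$. Along a sequence $\nu\to0$ we therefore have $T_\nu\to T_{\max}\in(0,\infty]$. By the Arzel\`a--Ascoli theorem, a subsequence of $b^\nu$ converges in $H^M\cap L^2(\jb x^{2M-2}dx)$, locally uniformly on $[0,T_{\max})$. The limit $b$ solves \eqref{eq:nl} and has the stated bounds. The uniform Lipschitz bound gives the claim about finite $T_{\max}$.

\textbf{Uniqueness.} If $\tilde b$ is another solution in the same class, then $w=\tilde b-b$ solves
\[
\p_tw+(e_3+b)\cdot\nabla\curl w=-w\cdot\nabla\curl\tilde b+\curl\tilde b\cdot\nabla w+\curl w\cdot\nabla b .
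\]
Lemma~\ref{lem:en} gives $w=0$ on every interval $[0,T]$ on which $|\nabla^{\le2}\tilde b|\le2\eps_1m$. Since $\|m^{-1}\nabla^{\le2}\tilde b\|_\infty$ is continuous in time, a continuity argument gives $\tilde b=b$.
\end{proof}

\end{document}
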